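# Admissible cover correspondences with elliptic target are quasimodular in the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schmitt and van Zelm computed the boundary pullbacks of admissible cover cycles and the pull–push of tautological classes, one Hurwitz space at a time. For covers of a moving genus one curve we describe the dependence on the degree. In every genus and for every ramification profile, the pull–push of an arbitrary cohomology class is a quasimodular form of explicitly bounded weight. This proves Lian's conjecture on $d$-elliptic loci in $H^*(\overline M_g)$ for all $g$, and in the Chow ring for $g\le7$.

## 1. Introduction

### Known results

A space $\overline H$ of admissible covers has a source map $\phi$ and a target map $\delta$ to moduli spaces of stable curves. For Galois covers, Schmitt and van Zelm [SvZ, Theorems 1 and 2] gave a graph sum for each boundary pullback $\xi_A^*\phi_*[\overline H]$, and proved that $\delta_*\phi^*$ preserves tautological classes. Lian [Li2] extended this calculus to non-Galois covers.

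These formulas treat each degree $d$ separately. If the two genera and the ramification are fixed, Riemann–Hurwitz determines $d$ unless the target has genus one. For that case, Lian [Li1, Conjecture 1] conjectured that the classes of simply branched covers are the coefficients of a quasimodular form with values in $A^{g-1}(\overline M_g)$. These classes need not be tautological, already for $d=2$ [vZ]. The best results I know are the following.

* Hurwitz numbers of a torus are quasimodular (Dijkgraaf, Kaneko–Zagier, Eskin–Okounkov [EO]). So are the Gromov–Witten classes of a *fixed* elliptic curve (Oberdieck–Pixton [OP]).
* Lian's conjecture holds for $g=2,3$, with some marked variants in genus 2 [Li1, Li2].
* On the *open* space $M_g$, the classes form a cusp form of weight $2g$ in cohomology (García–Greer–Iribar López [GGI]; for $\mathcal A_g$ see also Yao [Y]).

Extending such modularity statements over the boundary is posed as a problem in [Ob, §1].

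### New results

A **type** $\tau$ consists of finite nonempty sets $I$ and $B$, a map $\pi:I\to B$, and integers $e_i\ge1$ $(i\in I)$ with $\sum(e_i-1)=2g-2$. Let $\overline H_{\tau,d}$ be the Harris–Mumford stack of degree $d$ admissible covers $f:C\to E$ such that:

* $(E,(x_b)_{b\in B})\in\overline M_{1,B}$, and $C$ is connected of genus $g$;
* $C$ carries distinct points $p_i\in f^{-1}(x_{\pi(i)})$ of ramification index $e_i$;
* no other smooth point of $C$ is ramified.

It has maps $\phi$ to $\overline M_{g,I}$ and $\delta$ to $\overline M_{1,B}$. Let $\mathrm{QM}_{\le w}\subset\mathbb Q[E_2,E_4,E_6]$ be the span of the quasimodular forms of weight at most $w$.

**Theorem A.** *For every type $\tau$ and every $\alpha\in H^k(\overline M_{g,I},\mathbb Q)$,*
$$\sum_{d\ge1}\delta_*\phi^*(\alpha)\,q^d\ \in\ H^k(\overline M_{1,B},\mathbb Q)\otimes \mathrm{QM}_{\le 2g+2|I|-k}.$$

**Corollary B.**

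1. *For every stable graph $A$, the series $\sum_d\xi_A^*\phi_*[\overline H_{\tau,d}]\,q^d$ lies in $H^*(\overline M_A)\otimes\mathrm{QM}_{\le 2g+2|I|-2|B|}$.*
2. *Lian's conjecture holds in $H^{2g-2}(\overline M_g)$ for all $g\ge2$, with weight at most $2g$. It holds in $A^{g-1}(\overline M_g)$ for $g\le7$.*
3. *For tautological $\alpha$, Theorem A holds in the tautological Chow ring $R^*(\overline M_{1,B})$.*

Thus, for elliptic targets, both formulas of Schmitt–van Zelm are determined in all degrees by finitely many degrees, through universal linear relations. The pull–push statement also covers non-tautological and odd classes. The weight $2g$ in (2) is attained for $g=2$ [Li1] and $g=12$ [GGI]. I do not prove the Chow version of (2) for $g\ge8$.

The proof is an induction on $g$ by boundary pullback, as in [SvZ]. Section 3 reduces to simply branched covers. Section 4 treats nodal targets, adapting the graph sums of [OP] and the Siegel–Veech weights of [GM]. Sections 5 and 6 treat the interior, using a Künneth reduction in the spirit of [CLP]. Harer's vanishing theorem leaves only the group $H^{4g-5}(M_g,\mathbb V^{\otimes m})$. We show that its lowest weight classes lift to compact support. This lets us use theta series, as in [GL], with no estimates at the boundary.

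**Conventions.** In proofs we use complex coefficients, take classes to be homogeneous, and suppress Koszul signs. We use two facts [De, 8.2.7–8.2.8] about a normal crossings divisor in a smooth proper Deligne–Mumford stack. A class vanishing on the complement is a sum of Gysin images from the normalized components. A class vanishing on the normalization vanishes on the divisor.

## 2. Boundary formulas uniform in the degree

### Three series

Suppose a node of $E$ has smoothing parameter $t$, and the nodes above it have ramification indices $\mu_j$ and smoothing parameters $s_j$. The local equations of $\overline H_{\tau,d}$ are $t=s_j^{\mu_j}$, for all nodes of $E$ [HM, §4; ACV]. So $\delta$ is proper and quasi-finite, and étale over $M_{1,B}$. Along a boundary divisor,
$$\operatorname{ord}(t)=\prod_l\mu_l,\qquad \operatorname{ord}(s_j)=\mu_j^{-1}\prod_l\mu_l. \tag{2.1}$$

Let $\omega$ generate $H^0(\omega_E)$. Then $f^*\omega$ is a section of $\omega_C$. It therefore has no residue at separating nodes and vanishes on rational tails. This gives:

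**(F)** *Nodes over a nonseparating node are nonseparating. Rational tails of $C$ map into rational tails of $E$.*

Let $\xi:\overline M_{0,B\sqcup\{0,\infty\}}\to\overline M_{1,B}$ be the gluing map. We consider three series $X_\tau(\alpha,\gamma)=\sum_dq^d\int\phi^*\alpha\cdot\delta^*\gamma$.

* For $X=Z$, integrate over $[\overline H_{\tau,d}]$.
* For $X=N$, take $\gamma$ on $\overline M_{0,B\sqcup\{0,\infty\}}$ and integrate over $\xi^![\overline H_{\tau,d}]$. The components of this cycle have multiplicity $\prod\mu_l$.
* For $X=N'$, proceed as for $N$, but also choose a node over $0\sim\infty$ and an order of its branches. Divide the multiplicity by the ramification index of that node. Here $\phi$ cuts $C$ at the node and stabilizes, so $\alpha$ is a class on $\overline M_{g-1,I\sqcup\{+,-\}}$.

The projection formula gives
$$Z_\tau(\alpha,\xi_*\gamma)=N_\tau(\alpha,\gamma).\tag{2.2}$$

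We also allow *disconnected types*. These are finite collections of types $\tau_v$ with the same $B$, one for each connected component of $C$. The class $\alpha$ then lives on the product of the source moduli spaces. For $N'$ we specify which component is cut. Every component has genus at least one.

Put $W(\tau)=\sum_i(e_i+1)$. For connected $\tau$ this equals $2g-2+2|I|$. Put $\epsilon_Z=2$ and $\epsilon_N=\epsilon_{N'}=0$. Call $X_\tau(\alpha,\gamma)$ **good** if it is quasimodular of weight at most
$$W(\tau)-\deg\alpha+\epsilon_X .$$

**Theorem 2.1.** *All series $Z$, $N$ and $N'$ are good.*

The case of $Z$ is Theorem A, by Poincaré duality.

**Lemma 2.2.** *Let $\tau=(\tau_v)$ be disconnected. If all $N$- and $N'$-series of the $\tau_v$ are good, so are those of $\tau$. If the $Z$-series of the $\tau_v$ are also good, so are those of $\tau$.*

*Proof.* Write $\Phi^X_\tau(\alpha)$ for the series of pushforwards of $\phi^*\alpha$ to the target moduli space. The cycle for $\tau$ is the intersection product, over that space, of the cycles for the $\tau_v$. Indeed, by quasi-finiteness this can be checked over the open stratum, where the reduced stacks are étale and the multiplicities multiply. Hence
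$$\Phi_\tau\Big(\bigotimes_v\alpha_v\Big)=\prod_v\Phi_{\tau_v}(\alpha_v).$$
For $N'$, one factor is of kind $N'$ and the others are of kind $N$. Since $W$ is additive, the first assertion follows.

For $Z$, put $w_v=W(\tau_v)-\deg\alpha_v$. Write $\Phi^Z_{\tau_v}(\alpha_v)=\Phi_0+\Phi_1+\Phi_2$, where $\Phi_0$ has weight at most $w_v$, and $\Phi_p$ has pure weight $w_v+p$ for $p=1,2$. Since $N$ is good, $\xi^*\Phi_1=\xi^*\Phi_2=0$. Since all weights are even, $\Phi_2$ has even cohomological degree.

Let $L^\bullet$ be the Leray filtration of the $j$-invariant $\varpi:\overline M_{1,B}\to\mathbb P^1$. A class in $\ker\xi^*$ vanishes on the fibre over $\infty$, hence on nearby fibres, hence on all fibres. So it lies in $L^1$.

The fibre of $\overline M_{1,B}\to\overline M_{1,1}$ over a smooth $E$ is an iterated blow-up of $E^{|B|-1}$ along diagonals. Its cohomology is generated by $H^1(E^{|B|-1})$ and exceptional divisors, so the automorphism $-1$ acts by $-1$ in odd degree. Thus $R^{\rm odd}\varpi_*\mathbb C$ is supported at $\infty$, and even classes in $L^1$ lie in $L^2$.

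Therefore $\Phi_p$ has coefficients in $L^p$. The Leray filtration is multiplicative and $L^3=0$, so the product has weight at most $\sum w_v+2$. ∎

### Rational tails of the target

Let $\tau$ be connected. For $S\subset B$ with $|S|\ge2$, let $\Delta_S$ be the divisor where the points of $S$ lie on a rational tail of $E$.

Over $\Delta_S$, a **cap** is a connected component of the preimage of the tail that contains some $p_i$. The other components of that preimage map isomorphically to the tail. A cap $P$ has genus $g_P$ and contains $m_P\ge1$ of the $p_i$. Its *poles* are its points over the attaching node; call their orders $\eta_j$. Riemann–Hurwitz gives
$$\sum_{p_i\in P}(e_i+1)-\sum_j(\eta_j+1)=2g_P-2+2m_P.\tag{2.3}$$
Generically, a cap with $m_P=1$ is a map $z\mapsto z^e$, and $\phi$ contracts it.

The cover of the rest of $E$, marked by the remaining $p_i$ and by the poles, has a possibly disconnected type $\tau'$. It has $|B|-|S|+1$ target markings. A **shape** $\sigma$ consists of $S$, the discrete data of the caps, and $\tau'$. By (2.3), the shapes form a finite set independent of $d$.

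Call $\sigma$ **polynomial** if every cap is rational with a single pole. In that case $\tau'$ is connected of genus $g$. Otherwise every component of $\tau'$ has genus less than $g$, and some cap has $m_P\ge2$.

The Cartier divisor $\delta^*\Delta_S$ splits into open and closed parts $D_\sigma$. Let $T_\sigma$ be the stack of caps of shape $\sigma$. It has dimension $|S|-2$ and does not depend on $d$. By (2.1), in each of the three theories, $[D_\sigma]$ is the image of
$$(\text{a positive constant independent of }d)\cdot[\text{cycle for }(\tau',d)]\times[T_\sigma].$$
Put $X_\sigma(\alpha,\gamma)=\sum_dq^d\int_{D_\sigma}\phi^*\alpha\cdot\delta^*\gamma$, where $\gamma$ may be any class on $\Delta_S$.

**Lemma 2.3.** *If the $X$-series of $\tau'$ are good, then $X_\sigma(\alpha,\gamma)$ is quasimodular of weight at most*
$$W(\tau)-\deg\alpha+\epsilon_X-2\,\#\{P:m_P\ge2\}.$$

*Proof.* Pull $\alpha$ back to the product of the source moduli space of $\tau'$ with the moduli spaces of the caps having $m_P\ge2$. Take Künneth components $\alpha'\otimes\alpha''$, and do the same for $\gamma$. This writes $X_\sigma$ as a finite linear combination of series $X_{\tau'}(\alpha',\gamma')$.

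Up to finitely many choices, a cap is determined by the images of its marked points in $\mathbb A^1$, modulo the affine group. So only terms with $\deg\alpha''\le\sum_{m_P\ge2}(2m_P-4)$ contribute. By (2.3), $W(\tau)-W(\tau')\ge\sum_{m_P\ge2}(2m_P-2)$. The bound follows. ∎

Now let $A$ be a one-edge graph for the source moduli space. For $X=N,N'$, assume that $A$ splits off a rational tail with markings in $I$. The boundary formula of [SvZ, Li2] takes the form
$$X_\tau(\xi_{A*}\alpha,\gamma)=\sum_{\sigma,\nu}\frac1{\eta_\nu}X_\sigma(\alpha,\gamma)+\begin{cases}\frac12N'_\tau(\alpha,\xi^*\gamma)&\text{if $X=Z$ and $A$ is a loop,}\\0&\text{otherwise.}\end{cases}\tag{2.4}$$
Here $\nu$ runs over the identifications of the edge of $A$ with a pole, of order $\eta_\nu$, of a cap having $m_P\ge2$.

To see this, note that the smoothing parameter of a node of the stabilized source is the product of the $s_j$ along the chain of nodes contracted to it. Apply (2.1) at the generic point of each boundary divisor. By (F), nonseparating target nodes contribute only when $A$ is a loop. The factor $\frac12$ appears because $\xi$ has degree two onto its image.

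The proof of Lemma 2.3 applies unchanged to classes on $\overline M_A$. Since $\deg\xi_{A*}\alpha=\deg\alpha+2$, *the left side of (2.4) is good whenever the series of the types $\tau'$ that occur, and the $N'$-term if present, are good.*

## 3. Reduction to simply branched covers

A **light type** is a connected type in which some of the $p_i$, together with their images, are declared *hidden*. Each hidden $p_i$ must have $e_i=2$ and be alone in its fibre of $\pi$. Let $J\subset I$ and $K\subset B$ index the remaining, *visible*, points.

Forget the hidden points and give the visible points infinitesimal weight. The points $0,\infty,+,-$ keep weight one. This maps the source and target moduli spaces to smooth proper Hassett spaces [Has]. In these spaces visible points may coincide, and rational tails carrying only such points are contracted. A **light series** is one in which $\alpha$ and $\gamma$ are pulled back from these spaces.

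Let $\tau_{g,n}$ be the light type with $\pi$ bijective, $2g-2$ hidden points, and $n$ visible unramified points.

**Proposition 3.1.** *Fix $X$ and $g$. Assume that the following are good:*

* *the $X$-series of all types whose components have genus less than $g$;*
* *the light $X$-series of $\tau_{g,n}$ for all $n\ge1$;*
* *if $X=Z$, all $N$-series.*

*Then all $X$-series of connected types of genus $g$ are good.*

*Proof.* **Step 1: light series with $J\ne\emptyset$ and $\pi$ surjective.** We induct on $|J|$, and then on $c=\sum_{i\in J}e_i-|K|$. The case $c=0$ is $\tau_{g,n}$.

Lemma 2.3 applies to every non-polynomial shape, by the first assumption. For a polynomial shape, both maps to the Hassett spaces are constant along $T_\sigma$. Such a shape therefore contributes nothing to a light series unless $|S|=2$.

Let $\tau^+$ be a light type with $c>0$.

*Case 1: some fibre of $\pi$ has at least two elements.* Split it into two nonempty fibres, over $a$ and $b$. This gives a type $\tau$ with smaller $c$ and with $W(\tau)=W(\tau^+)$. The divisor $\{x_a=x_b\}$ in the light target space is a section of a forgetful map, so every light class $\gamma$ for $\tau^+$ extends to one for $\tau$. This divisor pulls back to $\sum_{S\ni a,b}\Delta_S$. Hence
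$$X_\tau(\alpha,\gamma\cdot[x_a=x_b])=\sum_{\sigma:\ a,b\in S}X_\sigma(\alpha,\gamma).$$
The left side is good by induction. Consider the polynomial shapes with $S=\{a,b\}$. If some $m_P\ge2$, the term is a multiple of a light series with fewer visible points and smaller $W$. The shape with all $m_P=1$ gives a positive multiple of $X_{\tau^+}(\alpha,\gamma)$. That series is therefore good.

*Case 2: $\pi$ is bijective.* Some visible $p_i$ is ramified. Lower its index by one and add a hidden point. This gives a type $\tau$ with smaller $c$ and with $W(\tau)=W(\tau^+)+2$. Let $e$ be the new index and $a=\pi(i)$. Let $\psi_i$ be the light cotangent class and $\lambda$ the Hodge class of the target. On the cycle for $\tau$,
$$e\psi_i-\lambda=\sum_{\sigma:\ a\in S}c_\sigma D_\sigma .\tag{3.1}$$
Here $c_\sigma=1-e/\deg P$ if the cap $P\ni p_i$ is rational with one pole, and $c_\sigma=1$ otherwise.

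To prove (3.1), let $\tilde\psi_i$ be the cotangent class of the unstabilized curve $C$ at $p_i$. Then $e\tilde\psi_i=\delta^*\psi_a$, and $\psi_a=\lambda+\sum_{S\ni a}\Delta_S$. By (2.1), $\tilde\psi_i-\psi_i=\sum D_\sigma/\deg P$, summed over the shapes for which $P$ is rational with one pole. Combining these gives (3.1).

Integrate (3.1) against $\alpha$ and $\gamma$. The left side is quasimodular of weight at most
$$W(\tau)-2-\deg\alpha+\epsilon_X=W(\tau^+)-\deg\alpha+\epsilon_X .$$
For the $\psi_i$ term this holds by induction. For the $\lambda$ term, use $\lambda=\frac1{24}\xi_*1$ and (2.2) if $X=Z$, and $\xi^*\lambda=0$ otherwise. Non-polynomial shapes satisfy the same bound by Lemma 2.3.

A polynomial shape with $S=\{a,b\}$ has $c_\sigma\neq0$ exactly when both marked points lie on one cap. In that case $c_\sigma>0$ and $W(\tau')=W(\tau)-2$. If $b$ is visible, the term has fewer visible points. If $b$ is hidden, the cap is the polynomial $z^e(z-1)$, and the term is a positive multiple of $X_{\tau^+}(\alpha,\gamma)$. At least one hidden $b$ exists, so this series is good.

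**Step 2: all series.** We induct on $|B|$. If $b\notin\pi(I)$, forgetting $x_b$ replaces $\gamma$ by its pushforward and does not change $W$. So assume that $\pi$ is surjective, and make all points visible.

The maps to the Hassett spaces are isomorphisms away from the rational tail divisors. Hence each of $\alpha$ and $\gamma$ is a light class plus Gysin images from such divisors. Step 1 handles the light parts. Lemma 2.3 and (2.4) reduce the other terms to types with smaller $|B|$ or smaller genus. ∎

## 4. Nodal targets

**Proposition 4.1.** *All series $N$ and $N'$ are good.*

Let $X\in\{N,N'\}$. By induction on $g$, Lemma 2.2 and Proposition 3.1, it suffices to treat the light series of $\tau_{g,n}$.

The light target space is the toric Losev–Manin space. Its cohomology is spanned by the strata of chains of $k$ projective lines, indexed by ordered partitions $J_1\sqcup\dots\sqcup J_k$ of $\{1,\dots,n\}$ into nonempty sets. Let $\gamma$ be such a class, of degree $2k-2$. We have $W(\tau_{g,n})=2n+6g-6$, and the cycle has dimension $n+2g-3$. So we must prove quasimodularity of weight at most
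$$2g-2+2k.\tag{4.1}$$

### Input from Gromov–Witten theory

For $J\neq\emptyset$, consider possibly disconnected $J$-marked stable maps to $\mathbb P^1$ with profiles $\mu,\nu$ over $0,\infty$. Require one chosen marking to map to $1$. Let $\mathsf{GW}_J(\mu,\nu)$ be the pushforward of the virtual class to the moduli of source curves. We use two known descriptions of it.

**(i)** It is a sum of terms, each consisting of one double ramification cycle carrying all of $J$, together with trivial cylinders. A cylinder of degree $w$ contributes $1/w$. This follows from the product rule, rigidification, and the vanishing of stable components without a point condition; see [OP, §1]. The double ramification cycle of genus $g'$ is a polynomial of degree at most $2g'$ in its signed ramification orders (Pixton–Zagier [Pi]; see also [Sp]).

**(ii)** (Nesterov–Schimpf [NS, Theorem 2.7 and Proposition 2.6], for $\mathbb P^1$ with two relative points.) It is the sum of the following terms, each divided by the number of automorphisms of its discrete data.

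Take the cycle of admissible covers of a genus zero curve, with profiles $\mu,\nu$ and with further moving target points $b$. Over each $b$ attach a nonempty collection of curves $P$. The curve $P$ has genus $g_P$, carries $n_P$ of the markings $J$, and is attached at $\ell_P\geq1$ points whose ramification indices form a partition $\eta_P$. All markings, and all ramification points away from $0,\infty$, must be used. The trivial sheet $(g_P,n_P,\eta_P)=(0,0,(1))$ is omitted, and unstable $P$ are contracted. Insert
$$\prod_b\Big[z\prod_{P\text{ over }b}\mathsf I_P(z)\Big]_{z=-\psi_b},$$
discarding negative powers of $z$.

Here $\mathsf I_P$ is an explicit Laurent polynomial, independent of $\mu$ and $\nu$, with coefficients in the cohomology of the moduli space of $P$. We need only two consequences of its formula:

* $\deg_z\mathsf I_P\le g_P-1$.
* If $g_P=0$ and $\ell_P=1$, then $\deg_z\mathsf I_P\le-2$, except that $\mathsf I_P=1/z$ for $(n_P,\eta_P)=(1,(1))$ and $(0,(2))$.

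### Comparison with admissible covers

Glue $\mathsf{GW}_{J_1}(\mu^0,\mu^1),\dots,\mathsf{GW}_{J_k}(\mu^{k-1},\mu^0)$ cyclically, with the factor $\prod_l\mu^j_l/|\mathrm{Aut}\,\mu^j|$ at each junction. Keep the connected curves of genus $g$, integrate $\alpha$, and sum over the partitions $\mu^j$ of $d$ with weight $q^d$. For $X=N'$, also cut at a part of $\mu^0$, in both orders, and divide by that part. Call the resulting series $\mathcal G$.

Substitute (ii) into $\mathcal G$. Riemann–Hurwitz gives
$$2g-2=\sum_P(|\eta_P|+\ell_P+2g_P-2),\tag{4.2}$$
so only finitely many collections of curves $P$ occur.

Suppose first that all $P$ have $g_P=0$ and $\ell_P=1$. Then each $b$ carries exactly one $P$, of one of the two exceptional kinds. By (2.1), these terms add up to $X_{\tau_{g,n}}(\alpha,\gamma)/(2g-2)!$.

After Künneth decomposition, the other terms form a finite combination of series $X_{\tau'}(\alpha',\gamma')$ whose components have genus less than $g$. The target markings $B'$ are the points $b$, and $W(\tau')=\sum_P(|\eta_P|+\ell_P)$. The class $\gamma'$ is a chain stratum of degree $2k-2$ times $\prod\psi_b^{a_b}$, where $a_b\le1+\sum_{P\text{ over }b}(g_P-1)$. Since $\deg\alpha'+\deg\gamma'=2|B'|-2$, equation (4.2) gives
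$$W(\tau')-\deg\alpha'=\sum_P(|\eta_P|+\ell_P)+2k+2\sum_b(a_b-1)\le 2g-2+2k .$$
By induction these terms are quasimodular and satisfy the bound (4.1). It remains to prove the same for $\mathcal G$.

### The graph sum

By (i), $\mathcal G$ is a finite sum over connected graphs with vertices $1,\dots,k$, of genera $g_v$. An edge is a chain of nodes and cylinders. It has a signed weight $w\neq0$, passes $m$ times over the junction $\mu^0$, and contributes $|w|q^{m|w|}$. The weights balance at each vertex.

For an edge between $u<v$ we have $m\ge0$ if $w>0$, and $m\ge1$ if $w<0$. For a loop, $m\ge1$. In $N'$, the cut edge has the extra factor $m/|w|$. The vertices contribute a polynomial in the weights of degree at most $2\sum g_v$. We treat each of its monomials separately.

Put $G_{2r}=\sum_{m,w\ge1}w^{2r-1}q^{mw}\in\mathrm{QM}_{\le2r}$. A loop carrying $w^a$ contributes zero if $a$ is odd. If $a$ is even, an uncut loop contributes $2G_{a+2}$. A cut loop contributes $2G_2$ for $a=0$, and $2q\frac d{dq}G_a$ for even $a\ge2$. In all cases the weight is at most $a+2$.

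For the other edges, put $\partial=\zeta\frac d{d\zeta}$ and
$$\Theta=q^{1/8}(\zeta^{1/2}-\zeta^{-1/2})\prod_{m\ge1}(1-q^m)(1-q^m\zeta)(1-q^m/\zeta),\qquad\Psi=\partial\log\Theta .$$
For $|q|<|\zeta|<1$ we have
$$\mathsf P(\zeta):=\sum_{w\ge1}w\,\frac{\zeta^w+q^w\zeta^{-w}}{1-q^w}=-\partial\Psi,$$
$$\mathsf P'(\zeta):=\sum_{m,w\ge1}mq^{mw}(\zeta^w+\zeta^{-w})=\tfrac18-G_2-\tfrac12(\partial\Psi+\Psi^2).$$
The second identity is the heat equation $q\frac d{dq}\Theta=\frac12\partial^2\Theta$.

An edge between $u<v$ carrying $w^a$ gives the factor $(\partial^a\mathsf P)(\zeta_u/\zeta_v)$, or $(\partial^a\mathsf P')(\zeta_u/\zeta_v)$ if it is cut. Balancing means taking the constant term of the product in the region $|q\zeta_k|<|\zeta_1|<\dots<|\zeta_k|$.

Let $R_k$ be the algebra generated by quasimodular forms and the functions $(\partial^a\Psi)(\zeta_u/\zeta_v)$ with $u\ne v$. Give such a function weight $a+1$. The full product lies in $R_k$ and has weight at most
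$$2\sum g_v+2\#\{\text{edges}\}=2g-2+2k.$$
The following lemma, which uses the residue method of [OP, GM], therefore finishes the proof of Proposition 4.1.

**Lemma 4.2.** *If $F\in R_k$ has weight at most $w$, its constant term is quasimodular of weight at most $w$.*

*Proof.* The case $k=1$ is trivial. Let $k\ge2$, and let $T$ be the substitution $\zeta_1\mapsto q\zeta_1$. Since $\Psi(q\zeta)=\Psi(\zeta)-1$ and $\Psi(1/\zeta)=-\Psi(\zeta)$, the function $F$ is a polynomial in $\Psi(\zeta_1/\zeta_2)$ with $T$-invariant coefficients in $R_k$. Solving a polynomial difference equation gives $F=T\tilde F-\tilde F$, with $\tilde F\in R_k$ of weight at most $w+1$.

The constant term of $F$ in $\zeta_1$ is then minus the sum of the residues of $\tilde F\,d\zeta_1/\zeta_1$ at the points $\zeta_1=q\zeta_v$, $v\ge2$. We have $\Psi(e^z)=z^{-1}+\sum_{r\ge1}c_rE_{2r}z^{2r-1}$ with $c_r\in\mathbb Q$. So each residue lies in $R_{k-1}$ and has weight at most $w$. Induct on $k$. ∎

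## 5. The interior

Add to $\tau_{g,n}$ a visible target point $x_0$ with no marked preimage. We allow $n=0$ if $g\ge2$. Let $\overline{\mathcal C}_n$ and $\overline{\mathcal E}_n$ be the light source and target spaces, and let $\mathcal C_n$ and $\mathcal E_n$ be their loci of smooth curves.

Then $\mathcal E_n$ is the $n$-th fibre power of the universal elliptic curve, with origin $x_0$. If $g\ge2$, then $\mathcal C_n$ is the $n$-th fibre power of the universal curve over $M_g$. If $g=1$, then $\mathcal C_n\cong\mathcal E_{n-1}$.

Let $\Gamma_{n,d}$ be the pushforward of the Hurwitz cycle to $\overline{\mathcal C}_n\times\overline{\mathcal E}_n$. It has dimension $2g-1+n$. Put
$$\Lambda_n(\alpha,\gamma)=\sum_dq^d\int_{\Gamma_{n,d}}\alpha\otimes\gamma .$$
This $Z$-series is good exactly when it is quasimodular of weight at most $2g-2+\deg\gamma$.

**Lemma 5.1.** *If $n\ge1$, and $\alpha$ and $\gamma$ come from $H_c^*(\mathcal C_n)$ and $H_c^*(\mathcal E_n)$, then $\Lambda_n(\alpha,\gamma)$ is good.*

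*Proof.* On $Y=\mathcal C_n\times M_{1,1}$ consider the local system $\mathbb L=\mathrm{Hom}(H_1(C,\mathbb Z),H_1(E,\mathbb Z))$. For a symplectic basis $a,b$ of $H^1(E,\mathbb Z)$, put $Q(h)=\int_Ch^*a\cup h^*b$. This makes $\mathbb L$ an even unimodular lattice of signature $(2g,2g)$.

Let $Y_d\to Y$ parametrize the $h$ with $Q(h)=d$ whose Hodge component $h^{0,2}$ vanishes. These are the homomorphisms $\mathrm{Jac}(C)\to E$ induced by maps $f:C\to E$ of degree $d$. The section $h^{0,2}$ vanishes transversally. Indeed, its derivative in the direction of $C$ is dual to the injective map $H^0(\omega_C)\to H^0(\omega_C^2)$ given by multiplication by $f^*\omega$. So $Y_d$ is the pullback of a Kudla–Millson special cycle under the period map.

Let $[Y_d,h^j]\in H^{2g}(Y,\mathrm{Sym}^j\mathbb L_{\mathbb C})$ be the class of $Y_d$ with coefficient $h^j$, and let $h^{[j]}$ be the harmonic part of $h^j$. By Kudla–Millson [KM] for $j=0$ and Funke–Millson [FM] in general, the series $\sum_{d\ge1}[Y_d,h^{[j]}]q^d$ is a modular form of weight $2g+j$, up to a constant term. This form is the cohomology class of a theta series summed over $\mathbb L$. It has level one by Poisson summation, because $\mathbb L$ is even and unimodular.

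Under the decomposition of $\mathrm{Sym}^j$ into harmonic tensors, $h^j$ is a fixed linear combination of the $Q(h)^rh^{[j-2r]}$. Multiplication by $Q(h)$ acts on the series as $q\frac d{dq}$. Hence
$$\sum_d[Y_d,h^j]\,q^d\ \text{ is quasimodular of weight at most }2g+j.\tag{5.1}$$

The general map on each component of $Y_d$ is simply branched, by a count of branch points. So over $\mathcal C_n\times\mathcal E_n$, the cycle $\Gamma_{n,d}$ is $(2g-2)!$ times the image of the locus
$$\{x_i-x_1=h(p_i-p_1)\text{ for }2\le i\le n\}\subset Y_d\times_{M_{1,1}}\mathcal E_n .$$

The space $H^2(\mathcal E_1)$ is one-dimensional. So the zero section is dual to the closed form $\beta$ given by the area form in the flat coordinates of $H_1(E,\mathbb R)/H_1(E,\mathbb Z)$. Use flat coordinates on $\mathrm{Jac}(C)$ as well. The locus above is then dual to
$$\bigwedge_{i=2}^n\big(x_i-x_1-h(p_i-p_1)\big)^*\beta=\sum_j\langle\Omega_j,h^j\rangle .$$
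Here $\Omega_j$ is a closed form on $\mathcal C_n\times\mathcal E_n$ with values in $\mathrm{Sym}^j\mathbb L_{\mathbb C}^\vee$, independent of $d$. It has degree $2n-2-j$ in the differentials of the $x_i$.

Thus $\Gamma_{n,d}$ restricts to the class $(2g-2)!\sum_j\langle\Omega_j,[Y_d,h^j]\rangle$. Pair this with the compactly supported class $\alpha\otimes\gamma$. The fibres over $Y$ have real dimension $2n$, so only terms with $j\le\deg\gamma-2$ survive. Now apply (5.1). ∎

Let $\mathbb V$ be the local system $H^1(C)$ on $M_g$.

**Lemma 5.2.** *For $g\ge2$ and $m\geq 0$, the lowest weight part $W_{4g-5+m}H^{4g-5}(M_g,\mathbb V^{\otimes m})$ lies in the image of $H_c^{4g-5}(M_g,\mathbb V^{\otimes m})$.*

*Proof.* By taking invariants, we may replace $M_g$ by a smooth finite Galois level cover $U$. Let $\overline U$ be the normalization of $\overline M_g$ in $U$, and let $\kappa$ be the pullback of the ample class $\kappa_1$. Looijenga [Lo] proved that $\kappa_1^{g-1}=0$ on $M_g$.

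Write $IH^r=IH^r(\overline U,\mathbb V^{\otimes m})$. Let $\mathcal I^r\subset IH^r$ be the image of $H^r_c(U,\mathbb V^{\otimes m})$, which is a Hodge substructure. Compactly supported cohomology is a module over $H^*(U)$, so $\kappa^{g-1}\mathcal I^{2g-1}=0$. Since $\dim U=3g-3$, this says exactly that $\mathcal I^{2g-1}$ consists of *primitive* classes.

By the Hodge–Riemann relations for intersection cohomology [Sa, Théorème 5.3.1], the pairing $\langle x,\kappa^{g-2}y\rangle$ is therefore nondegenerate on $\mathcal I^{2g-1}$. Hence
$$IH^{4g-5}=\kappa^{g-2}\mathcal I^{2g-1}\oplus(\mathcal I^{2g-1})^\perp .$$
The first summand comes from compact support. The second restricts to zero on $U$, by Poincaré duality. Finally, the image of $IH^{4g-5}$ in $H^{4g-5}(U,\mathbb V^{\otimes m})$ is the lowest weight part [PS]. ∎

## 6. Proof of Theorem 2.1

By Proposition 4.1, only $Z$ remains. We induct on $g$. By Lemma 2.2 and Proposition 3.1, it suffices to treat the light series of $\tau_{g,n}$. These are obtained from $\Lambda_n$ by inserting the divisor $[x_0=x_1]$. So we must show that every $\Lambda_n(\alpha,\gamma)$ is good.

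**Step 1: the series is good if $\alpha|_{\mathcal C_n}=0$ or $\gamma|_{\mathcal E_n}=0$.**

If $\gamma|_{\mathcal E_n}=0$, the pullback of $\gamma$ to $\overline M_{1,B}$ lies in the image of $\xi_*$. Apply (2.2).

If $\alpha|_{\mathcal C_n}=0$, the pullback of $\alpha$ to $\overline M_{g,I}$ vanishes on the locus of curves having a smooth component of genus $g$. So it is a sum of classes $\xi_{A*}\alpha_A$, where $A$ is a loop or has two vertices of positive genus. For these graphs only non-polynomial shapes occur in (2.4). They are good by induction, and the $N'$-term is good by Proposition 4.1.

Goodness therefore depends only on the restrictions of $\alpha$ and $\gamma$ to $\mathcal C_n$ and $\mathcal E_n$. The classes arising as restrictions are those of lowest weight [De], which we call *pure*. Purity is preserved by products, pullbacks and proper pushforwards.

**Step 2: three identities.** On either side, let $F$ forget the point $n+1$. This map is flat, being the universal curve. Let $\iota$ be its section on which the point $n+1$ equals the point $i$, for some $1\le i\le n$. Then
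$$\Lambda_{n+1}(F^*\alpha,\gamma)=q\tfrac d{dq}\Lambda_n(\alpha,F_*\gamma),\tag{6.1}$$
$$\Lambda_{n+1}(\alpha,F^*\gamma)=\Lambda_n(F_*\alpha,\gamma),\tag{6.2}$$
$$\Lambda_{n+1}(\iota_*\alpha,\gamma)=\Lambda_n(\alpha,\iota^*\gamma).\tag{6.3}$$

The first two follow from the equalities of cycles
$$(F\times1)_*\Gamma_{n+1,d}=d\,(1\times F)^*\Gamma_{n,d},\qquad(1\times F)_*\Gamma_{n+1,d}=(F\times1)^*\Gamma_{n,d}.$$
These can be checked at general points, where they are clear.

For (6.3), fact (F) shows that $p_i=p_{n+1}$ in $\overline{\mathcal C}_{n+1}$ forces $x_i=x_{n+1}$ in $\overline{\mathcal E}_{n+1}$. So $(\iota\times1)^!\Gamma_{n+1,d}$ is a pushforward under $1\times\iota$. Applying $(1\times F)_*$ and the second equality identifies it with $(1\times\iota)_*\Gamma_{n,d}$.

Also, $\Lambda_n$ is invariant under simultaneous permutation of the $p_i$ and the $x_i$.

**Step 3: the case $g\ge2$.** Let $\mathbb H$ be the local system $H^1(E)$. Multiplication by integers on the factors of $\mathcal E_n$ gives an eigenspace decomposition, compatible with weights:
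$$H^*(\mathcal E_n)=\bigoplus_{j\in\{0,1,2\}^n}H^*\Big(M_{1,1},\bigotimes_i\wedge^{j_i}\mathbb H\Big).$$
Take $\gamma$ in one summand. If $j_i=0$, then $\gamma$ is a pullback, and (6.2) removes the point $i$. If $j_i=2$, then $\gamma=[x_i=x_0]\,\gamma'$, where $\gamma'$ is pure and pulled back from the other factors. The class
$$\mathcal P=[x_i=x_{n+1}]-[x_i=x_0]-[x_{n+1}=x_0]$$
has $j_i=j_{n+1}=1$, and $\iota^*\mathcal P=-2[x_i=x_0]$. So (6.3) replaces $\gamma$ by $-\frac12\mathcal P\gamma'$. Neither operation changes $\deg\gamma$. We may therefore assume
$$\gamma\in H^s(M_{1,1},\mathbb H^{\otimes n}),\qquad s\in\{0,1\}.$$

Next decompose $\alpha$ using the relative Künneth projectors of the universal curve defined by the canonical class (see [PTY]). Every pure class on $\mathcal C_n$ is a sum of classes of two kinds:

* pullbacks of pure classes along a map forgetting one point;
* classes $\prod_{i\in T}\psi_i\cdot\alpha'$, where $T\subset\{1,\dots,n\}$ and $\alpha'\in H^r(M_g,\mathbb V^{\otimes(n-|T|)})$ is pure and pulled back from the factors outside $T$.

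For the first kind, the corresponding pushforward of $\gamma$ vanishes on $\mathcal E_{n-1}$. The series is good by (6.1) and Step 1.

A class of the second kind is invariant under permutations of $T$, so we may average $\gamma$ over them. Because $\mathbb H$ sits in odd degree, the invariants in $\mathbb H^{\otimes T}$ are $\wedge^{|T|}\mathbb H$. This vanishes for $|T|\ge3$, so we may assume $|T|\le2$.

We have $\deg\alpha=r+n+|T|$ and $\deg\gamma=s+n$. The series vanishes unless these add up to $2(2g-1+n)$, that is, unless
$$r=4g-2-|T|-s .$$
In particular $r\ge4g-5$. By Harer [Har], $H^r(M_g,\mathbb V^{\otimes m})=0$ for $r>4g-5$, and in that case Step 1 applies.

The only remaining case is $r=4g-5$, $|T|=2$, $s=1$. By Lemma 5.2, $\alpha'$ lifts to compact support, and hence so does $\alpha$. The class $\gamma$ also lifts, because the lowest weight part of $H^1(M_{1,1},\mathbb H^{\otimes n})$ is the parabolic cohomology. By Step 1 we may replace $\alpha$ and $\gamma$ by the images of these lifts. Lemma 5.1 then shows that the series is good.

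**Step 4: the case $g=1$.** Here $\mathcal C_n\cong\mathcal E_{n-1}$. The automorphism $-1$ kills the cohomology of $M_{1,1}$ with coefficients of odd weight. So on both sides, odd classes come from $H^1(M_{1,1},-)$ and even classes from $H^0(M_{1,1},-)$.

If $\alpha$ is odd, we may assume that $\gamma$ is odd too. Both lift to compact support as above, and Lemma 5.1 applies.

If $\alpha$ is even, it is a polynomial in the diagonals $[p_i=p_j]$, by the first fundamental theorem of invariant theory for $\mathrm{SL}_2$. A multiple of a diagonal lies in the image of $\iota_*$, so (6.3) lowers $n$. We are left with $\alpha=1$. Then $\deg\gamma=2n+2$ is the top degree, so $\gamma$ vanishes on the noncompact space $\mathcal E_n$, and Step 1 applies.

This completes the proof of Theorem 2.1, and hence of Theorem A. ∎

## 7. Proof of Corollary B

(1) Take $k=2|B|$ in Theorem A. By Poincaré duality, $\sum_d\phi_*[\overline H_{\tau,d}]q^d$ is quasimodular of weight at most $2g+2|I|-2|B|$. Now apply $\xi_A^*$.

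(2) Take $\pi$ bijective and all $e_i=2$, and push forward to $\overline M_g$. For $g\le7$, the cycle class map of $\overline M_g$ is an isomorphism [CL].

(3) Each coefficient $\delta_*\phi^*\alpha$ is tautological in the Chow ring, by the argument of [SvZ, Theorem 2] and [Li2, §6], which does not depend on the profile. Indeed, after marking all preimages of the $x_b$, a decorated stratum pulls back to a combination of components of preimages of strata. These are decorated by $\psi$ and $\kappa$ classes pulled back from the target. Finally, $R^*(\overline M_{1,B})$ injects into cohomology [Pe]. ∎

## References

[ACV] D. Abramovich, A. Corti, A. Vistoli, *Twisted bundles and admissible covers*, Comm. Algebra 31 (2003).

[CL] S. Canning, H. Larson, *On the Chow and cohomology rings of moduli spaces of stable curves*, arXiv:2208.02357.

[CLP] S. Canning, H. Larson, S. Payne, *Extensions of tautological rings and motivic structures in the cohomology of $\overline M_{g,n}$*, Forum Math. Sigma 12 (2024).

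[De] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).

[EO] A. Eskin, A. Okounkov, *Asymptotics of numbers of branched coverings of a torus and volumes of moduli spaces of holomorphic differentials*, Invent. Math. 145 (2001).

[FM] J. Funke, J. Millson, *Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms*, Amer. J. Math. 128 (2006).

[GGI] L. García, F. Greer, A. Iribar López, *Symplectic Noether–Lefschetz modularity*, arXiv:2611.37860.

[GL] F. Greer, C. Lian, *Modularity of $d$-elliptic loci with level structure*, with an appendix by N. Sweeting, arXiv:2411.00957.

[GM] E. Goujard, M. Möller, *Counting Feynman-like graphs: quasimodularity and Siegel–Veech weight*, J. Eur. Math. Soc. 22 (2020).

[Har] J. Harer, *The virtual cohomological dimension of the mapping class group of an orientable surface*, Invent. Math. 84 (1986).

[Has] B. Hassett, *Moduli spaces of weighted pointed stable curves*, Adv. Math. 173 (2003).

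[HM] J. Harris, D. Mumford, *On the Kodaira dimension of the moduli space of curves*, Invent. Math. 67 (1982).

[KM] S. Kudla, J. Millson, *Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables*, Publ. Math. IHÉS 71 (1990).

[Li1] C. Lian, *$d$-elliptic loci in genus 2 and 3*, arXiv:2004.06768.

[Li2] C. Lian, *The $\mathcal H$-tautological ring*, arXiv:2011.11565.

[Lo] E. Looijenga, *On the tautological ring of $M_g$*, Invent. Math. 121 (1995).

[NS] D. Nesterov, M. Schimpf, *Admissible covers and stable maps*, with an appendix by J. Schmitt, arXiv:2505.03487.

[Ob] G. Oberdieck, *Gromov–Witten theory of abelian varieties in families and modular forms*, arXiv:2608.16737.

[OP] G. Oberdieck, A. Pixton, *Holomorphic anomaly equations and the Igusa cusp form conjecture*, Invent. Math. 213 (2018).

[Pe] D. Petersen, *The structure of the tautological ring in genus one*, Duke Math. J. 163 (2014).

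[Pi] A. Pixton, *DR cycle polynomiality and related results*, preprint (2023).

[PS] C. Peters, M. Saito, *Lowest weights in cohomology of variations of Hodge structure (II)*, arXiv:0812.2132.

[PTY] D. Petersen, M. Tavakol, Q. Yin, *Tautological classes with twisted coefficients*, Ann. Sci. Éc. Norm. Supér. 54 (2021).

[Sa] M. Saito, *Modules de Hodge polarisables*, Publ. RIMS 24 (1988).

[Sp] P. Spelier, *Polynomiality of the double ramification cycle*, arXiv:2401.17421.

[SvZ] J. Schmitt, J. van Zelm, *Intersections of loci of admissible covers with tautological classes*, arXiv:1808.05817.

[vZ] J. van Zelm, *Nontautological bielliptic cycles*, Pacific J. Math. 294 (2018).

[Y] H. Yao, *Cohomological modularity of Noether–Lefschetz cycles on $\mathcal A_g(N)$*, arXiv:2611.37619.
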